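# Transcendence in the Eisenstein cohomology of arithmetic groups

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathbf G$ be a semisimple group over $\mathbb Q$, let $X$ be the locally symmetric space of a neat congruence subgroup, and let $E$ be a representation of $\mathbf G$ defined over $\mathbb Q$. Topology gives the complex cohomology $H^*(X,E)$ a $\mathbb Q$-structure. The theory of automorphic forms gives it a decomposition

$$H^*(X,E)=\bigoplus_{\{\mathbf Q\}}H^*_{\{\mathbf Q\}}(X,E)\tag{1}$$

indexed by associate classes of rational parabolic subgroups ([6], [10]). The summand for $\mathbf Q=\mathbf G$ is the cuspidal cohomology, and the sum of the others is the Eisenstein cohomology $H^*_{\rm Eis}$. Cusp forms decay rapidly, so they also define a subspace $H^*_{c,\rm cusp}$ of the cohomology with compact supports.

Nair [22] identified the weighted cohomology of Goresky, Harder and MacPherson [11] with Franke's weighted $L^2$ cohomology. This puts both structures on a family of groups interpolating between $H_c^*$ and $H^*$, and he raised the question of whether they are compatible ([22, 5.6]). For ordinary cohomology and general linear groups over number fields they are. This is due to Harder [13] for $\mathrm{GL}(2)$, to Clozel [9] for the cuspidal summand, and to Franke [10, Th. 20] in general. For other groups the question is recorded as open in [16].

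The usual method is the Manin–Drinfeld principle, which separates the summands by their Hecke eigenvalues. It does not apply when a cusp form has the eigenvalues of an Eisenstein series. Harder has conjectured that on certain Shimura varieties such coincidences produce nonsplit extensions of motives, attached to vanishing central $L$-values ([14]; see also [8, 6.4]). I know of no case in which (1) has been proved to be irrational.

The main result is that the answer to the question is negative, even over $\overline{\mathbb Q}$ and with trivial coefficients. Let $F$ be a number field with $r_1$ real and $r_2$ complex places, and put $b=2r_1+3r_2$.

THEOREM A. *Suppose that $r_2>0$, and let $\mathbf G=\mathrm{Res}_{F/\mathbb Q}\mathrm{Sp}(4)$. For every sufficiently small congruence subgroup, neither of the subspaces*

$$H^{b+1}_{c,\rm cusp}(X)\subset H^{b+1}_c(X,\mathbb C),\qquad H^{\dim X-b-1}_{\rm Eis}(X)\subset H^{\dim X-b-1}(X,\mathbb C)$$

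*is defined over $\overline{\mathbb Q}$.*

The obstruction is explicit (Theorem 4.3). When $F$ is imaginary quadratic the two degrees are $4$ and $6$. Any subfield of $\mathbb C$ containing $\overline{\mathbb Q}$ over which these subspaces are defined then contains a ratio $\log|u|/\log|\varepsilon|$, where $\varepsilon$ is a unit and $u$ an $S$-unit of a biquadratic field. The proof also gives a statement about periods.

COROLLARY A. *In the situation of Theorem A there is a closed cuspidal form on $X$ whose integrals over all compact rational cycles are algebraic, but whose integral over some rational cycle with boundary at infinity is transcendental.*

The failure passes to all Dynkin diagrams with a double bond.

THEOREM B. *Suppose that $r_2>0$, and let $\mathbf G'$ be the restriction to $\mathbb Q$ of a split simply connected group over $F$ of type $B_n$, $C_n$ ($n\ge2$) or $F_4$. For some congruence subgroup and some $E$, the decomposition (1) for $\mathbf G'$ is not defined over $\overline{\mathbb Q}$.*

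The forms that appear are theta lifts from an anisotropic $\mathrm O(2)$, as in Howe and Piatetski-Shapiro [15] and Soudry [26]. The proof of Theorem A has three parts.

The first (§2) shows that a certain theta kernel is algebraic, up to one scalar, as a class in the cohomology of the group of *rational points* of $\mathrm{Sp}(4)$ times a subgroup of $\mathrm{SO}(2)$. The class is obtained by evaluating at the origin the higher coherent cohomology of an indefinite line bundle on an abelian variety with complex multiplication. This way of producing group cohomology classes is used by Kallal and Venkatesh in their algebraic treatment of Kudla–Millson theory (see the account in [17]). Equivariant coherent classes on CM abelian varieties appear earlier in Kings and Sprang [18]. The version needed here is proved directly.

The second part (§3) concerns one finite place. There the lifts of the trivial and sign characters of $\mathrm O(1,1)$ are joined by a nonsplit extension. Globally, the second lift is cuspidal, while the first gives classes that survive at infinity.

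The last part (§4) integrates the kernel over the compact locally symmetric space of $\mathrm{SO}(2)$. A Hecke operator acts on this space by an irrational translation. The nonsplit extension converts the coordinates of the translation into periods of cusp forms, and Baker's theorem shows that one of them is transcendental.

Section 0 outlines the argument for $F=\mathbb Q(i)$. Theorem B is proved in Section 5. Section 6 treats weighted cohomology and lists what is left open. No use is made of the endoscopic classification.

## 0. Example: $F=\mathbb Q(i)$

This section is only an illustration, and nothing later depends on it. Let $L=\mathbb Q(i,\sqrt3)$, regarded as a binary quadratic space over $F$. Its special orthogonal group contains

$$\varepsilon=-(2+\sqrt3)^3,\qquad u=\frac{4+3\sqrt3}{4-3\sqrt3}.$$

The first is a unit, and the second is a unit away from $11$. The symmetric space of $\mathrm{SO}(2,\mathbb C)$ is a line. In a suitable coordinate $x$ these elements act by $x\mapsto x+1$ and $x\mapsto x+c$, where

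$$c=\frac{\log\big((43+24\sqrt3)/11\big)}{3\log(2+\sqrt3)}.$$

The theta kernel is a closed $4$-form on the product of this line with the symmetric space of $\mathrm{Sp}(4,\mathbb C)$. Its average over $x\in\mathbb R/\mathbb Z$ has the shape $\vartheta_1+dx\wedge\vartheta$. The class of $dx$ in $H^1(\langle\varepsilon,u\rangle,\mathbb C)$ is $\varepsilon^*+c\,u^*$. Algebraicity of the kernel therefore says that $\vartheta$ and $\vartheta_1+c\,u^*\cup\vartheta$ are algebraic, up to a common scalar.

The term $u^*\cup\vartheta$ is invisible in $H^4(X)$. When $\vartheta_1$ is cuspidal, however, this term leaves a nonzero trace in the kernel of $H^4_c(X)\to H^4(X)$. An automorphism of $\mathbb C$ over $\overline{\mathbb Q}$ that moves $c$ then moves $H^4_{c,\rm cusp}(X)$.

## 1. Preliminaries

1.1. *Notation.* Let $d=[F:\mathbb Q]$ and $r=r_2$. Let $\mathbf G=\mathrm{Res}_{F/\mathbb Q}\mathrm{Sp}(W)$, where $W$ is a symplectic space of dimension $2n$. From Section 3 on, $n=2$. Let $K$ be the standard maximal compact subgroup of $\mathbf G(\mathbb R)$, let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, and let $D$ be the symmetric space. A subscript $v$ denotes the component at a place of $F$.

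Put $G_f=\mathbf G(\mathbb A_f)$ and $X_U=\mathbf G(\mathbb Q)\backslash D\times G_f/U$ for neat compact open $U$. By strong approximation these are the quotients of $D$ by congruence subgroups. Let $H^j$ and $H^j_c$ be the direct limits of $H^j(X_U,\mathbb C)$ and $H^j_c(X_U,\mathbb C)$. The transition maps are injective. Let $H^j_!$ be the image of $H_c^j$ in $H^j$. Finally, let $\Sigma=\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$.

1.2. *The decomposition* ([4], [5], [6], [10]). Let $S_\infty$ be the space of smooth $K$-finite functions of uniform moderate growth on $\mathbf G(\mathbb Q)\backslash\mathbf G(\mathbb A)$. Let $S_{-\infty}$ be the subspace of functions that decay rapidly together with all derivatives. The $(\mathfrak g,K)$-complexes of these spaces compute $H^*$ and $H_c^*$, compatibly with the de Rham complexes. The *coefficients* of a form are the values of the corresponding cochain.

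Call $f$ *negligible along* $\mathbf R$ if every right translate of the constant term $f_{\mathbf R}$, restricted to the derived group of a Levi factor, is orthogonal to the cusp forms. By a theorem of Langlands, $S_\infty=\bigoplus S_{\{\mathbf Q\}}$, where $S_{\{\mathbf Q\}}$ consists of the functions negligible along all $\mathbf R\notin\{\mathbf Q\}$. This defines (1).

The cuspidal summand $S_{\{\mathbf G\}}$ lies in $S_{-\infty}$, and the image of its cohomology in $H_c^*$ is $H^*_{c,\rm cusp}$. In particular $H^*_{c,\rm cusp}$ *injects into* $H^*$. The cohomology of $S_{\{\mathbf G\}}$ is the space of harmonic cusp forms, on which the Poincaré pairing is perfect, and the other summands are orthogonal to it. So at each level $H^*_{\rm Eis}$ is the annihilator of $H^*_{c,\rm cusp}$. The two assertions of Theorem A are therefore equivalent.

1.3. *Complexes.* Let $C^\bullet$ and $C^\bullet_c$ be the direct limits of the complexes of smooth singular cochains on the $X_U$, without and with compact supports. They are complexes of smooth $G_f$-modules, and $\Sigma$ acts on them semilinearly.

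Write $\mathrm{Ext}^j(M,B)$ for the morphisms $M\to B[j]$ in the derived category of smooth modules. If $\Sigma$ acts semilinearly on $M$ and $B$, commuting with the group, then it acts on $\mathrm{Ext}^j(M,B)$ by transport of structure. This action respects composition. An element $f\in\mathrm{Ext}^j(M,B)$, with $M$ a module, induces a map $H(f):M\to H^j(B)$.

An equivariant map from $M$ to closed $j$-forms defines an element of $\mathrm{Ext}^j_{G_f}(M,C^\bullet)$. If the forms are cuspidal it also defines a lift of this element to $\mathrm{Ext}^j_{G_f}(M,C_c^\bullet)$.

LEMMA 1.1. *For a smooth $G_f$-module $M$, restriction to $D\times\{1\}$ gives an isomorphism $\mathrm{Ext}^j_{G_f}(M,C^\bullet)\cong\mathrm{Ext}^j_{\mathbf G(\mathbb Q)}(M,\mathbb C)$, compatible with $\Sigma$.*

*Proof.* The cochains on $D$ resolve $\mathbb C$, so the map is defined. For $M=\mathbb C[G_f/U]$ both sides are $H^j(X_U,\mathbb C)$. Every $M$ has a resolution by direct sums of such modules. □

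1.4. *A secondary invariant.* Suppose that $e\in\mathrm{Ext}^{j+1}(M,B)$ and $H(e)=0$. The truncation triangles of $B$ show that $e$ factors uniquely through $(\tau_{\le j}B)[j+1]$. Projecting to $H^j(B)[1]$ gives a class

$$\langle e\rangle\in\mathrm{Ext}^1(M,H^j(B)),$$

which is linear in $e$ and natural in $B$. If $\eta\in\mathrm{Ext}^1(M,M')$ and $f\in\mathrm{Ext}^j(M',B)$, then $H(f\circ\eta)=0$ and $\langle f\circ\eta\rangle=\pm H(f)_*\eta$.

1.5. *A torus and its units.* Fix an imaginary quadratic field $k\subset\mathbb C$ that does not embed in $F$. Let $L=F\otimes k$, and let $T$ be the norm one torus of $L/F$. Put

$$T_1=\{t\in T(F):\mathrm{Nm}_{L/k}(t)=1\}.$$

At a real place, $T_v$ is the circle of scalars in the $\mathbb C$-algebra $L_v=F_v\otimes_{\mathbb R}\mathbb C$. At a complex place $L_v\cong\mathbb C^2$, and $T_v$ is the product of this circle with $A_v=\{(a,a^{-1}):a>0\}$. Let $A=\prod A_v\cong\mathbb R^r$, with Lie algebra $\mathfrak a$. Write $t\in T(F\otimes\mathbb R)$ as $(z_v)_v\cdot|t|$, with $z_v$ in the circle and $|t|\in A$. For $t\in T(F)$ we have

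$$\mathrm{Nm}_{L/k}(t)=\prod_{v\mid\infty}z_v^{[F_v:\mathbb R]}.\tag{2}$$

Let $U_T\subset T(\mathbb A_{F,f})$ be the group of integral units congruent to $1$ modulo $3$, and let $\mathcal E=T(F)\cap U_T$. No nontrivial root of unity is congruent to $1$ modulo $3$. Hence $\mathcal E\subset T_1$, and by Dirichlet's theorem $t\mapsto|t|$ identifies $\mathcal E$ with a lattice in $A$. Fix a basis $\varepsilon_1,\dots,\varepsilon_r$ of $\mathcal E$, and let $x_1,\dots,x_r$ be the corresponding linear coordinates on $A$.

Call $u\in T_1$ *admissible* if $u\equiv1\pmod3$ and $u\mathcal O_L=\mathfrak Q\overline{\mathfrak Q}{}^{-1}$, where $\mathfrak q=\mathfrak Q\overline{\mathfrak Q}$ is a prime of $F$ that splits in $L$ and does not divide $6$. Put $c_i=c_i(u)=x_i(|u|)$.

LEMMA 1.2. *If $r>0$, there is an admissible $u$ for which some $c_i$ is transcendental.*

*Proof.* Let $L'$ be a Galois number field containing the ray class field of $L$ modulo $3$. Embed it in $\mathbb C$ so that $F\not\subset\mathbb R$, and let $\iota\in\mathrm{Gal}(L'/\mathbb Q)$ be complex conjugation. By Chebotarev's theorem there is an unramified prime $\mathfrak Q'\nmid6$ of $L'$ with Frobenius $\iota$. Let $p,\mathfrak q,\mathfrak Q$ be the primes below it in $\mathbb Q,F,L$.

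Since $\iota$ is nontrivial on $k$, the prime $p$ is inert in $k$. Since $\iota$ is nontrivial on $F$, the prime $\mathfrak q$ splits completely in $L'$. Thus $\mathfrak q$ splits in $L$, and $\mathfrak Q=(\pi)$ with $\pi\equiv1\pmod 3$. Let $u=\pi/\bar\pi$, the bar denoting conjugation over $F$. Then $\mathrm{Nm}_{L/k}(u)$ is a unit congruent to $1$ modulo $3$, so it equals $1$. Hence $u$ is admissible.

For the absolute value $\|\cdot\|$ of $L'\subset\mathbb C$ we have $\log\|u\|=\sum c_i\log\|\varepsilon_i\|$. Because $\iota$ fixes $\mathfrak Q'$, the number $\|u\|^2=u\,\iota(u)$ has valuation $2$ there, whereas the $\|\varepsilon_i\|^2$ are units. So $\log\|u\|$ is not in the $\mathbb Q$-span of the $\log\|\varepsilon_i\|$. By Baker's theorem [2, Th. 2.1], logarithms of algebraic numbers that are linearly independent over $\mathbb Q$ remain so over $\overline{\mathbb Q}$. The $c_i$ are therefore not all algebraic. □

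## 2. Algebraicity of the theta kernel

2.1. *The Weil representation* [27]. Let $V$ be $L$ with the quadratic form $\mathrm{Nm}_{L/F}$, so that $T=\mathrm{SO}(V)$. Regard $\mathbb W=V\otimes_FW$ as a symplectic space over $\mathbb Q$ by taking traces, and let $\mathcal H$ be its Heisenberg group. Use the standard additive character of $\mathbb A/\mathbb Q$.

The Schwartz space $\omega=\omega_\infty\otimes\omega_f=\mathcal S(V(\mathbb A_F)^n)$ carries the Schrödinger representation of $\mathcal H(\mathbb A)$ and the Weil representation of $\mathrm O(V)(\mathbb A_F)\times\mathbf G(\mathbb A)$. The orthogonal group acts by linear substitution. The functional $\theta(\Phi)=\sum_{y\in V^n}\Phi(y)$ is invariant under the rational points of all three groups. The $\overline{\mathbb Q}$-valued functions give a $\overline{\mathbb Q}$-form $\omega_f(\overline{\mathbb Q})$ of $\omega_f$, stable under their finite adelic points.

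The action of $k$ makes $\mathbb W_{\mathbb R}$ a complex vector space, and the symplectic form is the imaginary part of a Hermitian form. On $\mathbb W_v$ this form has signature $(n_v,n_v)$, where $n_v=n[F_v:\mathbb R]$, because $\mathbb W_v$ has a complex Lagrangian. Let $\mathfrak v=\mathbb W_{\mathbb R}^{0,1}$, an abelian subalgebra of the complexified Heisenberg algebra. Let

$$\mathcal K^\bullet=\omega_\infty\otimes\Lambda^\bullet\mathfrak v^*$$

be its Koszul complex, with differential $\delta$. The group $T(F\otimes\mathbb R)\times\mathbf G(\mathbb R)$ acts on this complex. Put $\mathcal G=T_1\times\mathbf G(\mathbb Q)$.

2.2. *A tower of line bundles.* Let $\Lambda\subset\mathbb W$ be a lattice on which the symplectic form takes even values. Functions on $(\Lambda\times\mathbb Z)\backslash\mathcal H(\mathbb R)$ with the standard central character are the sections of a line bundle $\mathcal L_\Lambda$ on the complex torus $B_\Lambda=\mathbb W_{\mathbb R}/\Lambda$. Right differentiation along $\mathfrak v$ defines a holomorphic structure on it. It is an Appell–Humbert bundle with trivial semicharacter, and it is symmetric and trivialized at the origin. These bundles are compatible with pullback as $\Lambda$ shrinks, and $\mathcal G$ acts on the tower.

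The map $\Phi\mapsto(h\mapsto\theta(\omega(h)\Phi))$ is an isomorphism from $\omega$ onto the smooth functions on $\mathcal H(\mathbb Q)\backslash\mathcal H(\mathbb A)$ with the standard central character [27]. Hence the direct limit of the Dolbeault complexes of the $\mathcal L_\Lambda$ is

$$\mathcal D^\bullet=\omega_f\otimes\mathcal K^\bullet,$$

equivariantly for $\mathcal G$ and $\mathcal H(\mathbb A_f)$. Restriction to the origin is the chain map $\mathcal D^\bullet\to\mathbb C$ given by $\theta$ in degree zero.

The bundle $\mathcal L_\Lambda$ is nondegenerate of index $nd$. By [21, §16] it has cohomology only in degree $nd$, of dimension $[\Lambda^\perp:\Lambda]^{1/2}$, where $\Lambda^\perp$ is the dual lattice. This is also the dimension of the $\Lambda\otimes\widehat{\mathbb Z}$-invariants in $\omega_f$. So $\mathcal K^\bullet$ has one-dimensional cohomology, in degree $nd$.

2.3. *A cocycle.* Fix $v\mid\infty$, and use the Fock model whose vacuum is the standard Gaussian on $V_v^n$. It is a polynomial ring in variables $Y_i,Z_j$ ($1\le i,j\le n_v$), and $\mathfrak v_v$ acts through the operators $\partial/\partial Y_i$ and $Z_j$. With $\alpha_i,\beta_j$ the dual basis of $\mathfrak v_v^*$,

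$$\delta=\sum_i\alpha_i\frac{\partial}{\partial Y_i}+\sum_j\beta_jZ_j.$$

The circle in $T_v$ fixes the vacuum. It has weight $1$ on $Y_i,\alpha_i,\beta_j$ and weight $-1$ on $Z_j$.

The element $\beta_1\cdots\beta_{n_v}$ is closed. It is not exact, even with Schwartz coefficients, since the image of each $Z_j$ is orthogonal to the vacuum. The same holds for the product of these elements over all $v$, which therefore generates $H^{nd}(\mathcal K^\bullet)$.

The complexified noncompact part of the Lie algebra of $\mathrm U(\mathbb W_v)$ acts on the Fock space through the operators $Y_iZ_j$ and $\partial^2/\partial Y_i\partial Z_j$. Its action on the Koszul complex commutes with $\delta$, and so is given by

$$P_{ij}=Y_iZ_j+\alpha_i\frac{\partial}{\partial\beta_j},\qquad P'_{ij}=\frac{\partial^2}{\partial Y_i\partial Z_j}-\beta_j\frac{\partial}{\partial\alpha_i}.$$

Let $\zeta_{ij},\zeta'_{ij}$ be the dual basis, and let all of $\alpha,\beta,\zeta,\zeta'$ anticommute. The total differential of the relative Lie algebra complex is $\delta+\sum\zeta_{ij}P_{ij}+\sum\zeta'_{ij}P'_{ij}$. Define

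$$\gamma_j=\beta_j+\sum_iY_i\zeta_{ij},\qquad\Omega_v=\gamma_1\cdots\gamma_{n_v}.$$

LEMMA 2.1. *The element $\Omega_v$ is closed and $K_v$-invariant, and the circle in $T_v$ acts on it with weight $n_v$.*

*Proof.* The $P'_{ij}$ kill $\Omega_v$, and $\partial\Omega_v/\partial Y_i=\sum_j\zeta_{ij}\,\partial\Omega_v/\partial\beta_j$. So the differential of $\Omega_v$ is

$$\sum_jZ_j\gamma_j\Omega_v+\sum_{i,j}(\alpha_i\zeta_{ij}+\zeta_{ij}\alpha_i)\frac{\partial\Omega_v}{\partial\beta_j}=0.$$

The maximal compact subgroup of $\mathrm U(\mathbb W_v)$ preserves $\sum Z_j\gamma_j$ and $\sum Z_j\beta_j$. Hence the $\gamma_j$ transform as the $\beta_j$ do, and $\Omega_v$ transforms by the same character as $\beta_1\cdots\beta_{n_v}$. This gives the weight of the circle. On $K_v$ the character is trivial, since it comes from the action of the semisimple group $\mathrm{Sp}(W_v)$ on the line $H^{nd}(\mathcal K^\bullet)$. □

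The component of $\Omega_v$ of Koszul degree zero is

$$\varphi_v=\prod_j\Big(\sum_iY_i\zeta_{ij}\Big).\tag{3}$$

This is the cocycle used in [1] and [7, VIII] to construct holomorphic forms for unitary groups.

Let $\kappa=\prod z_v^{n_v}$. By (2), $\kappa$ is trivial on $T_1$. The restriction of $\bigotimes_v\Omega_v$ to $\mathfrak a\oplus\mathfrak p$ therefore extends to a closed $\mathcal G$-invariant form $\Omega$ on $A\times D$, with values in $\mathcal K^\bullet$ and of total degree $nd$. Let $\varphi_\infty$ be its component in $\mathcal K^0=\omega_\infty$. The *theta kernel* is

$$\Theta(\phi)=\theta(\varphi_\infty\otimes\phi)\qquad(\phi\in\omega_f).$$

It is a $\mathcal G$-equivariant map from $\omega_f$ to closed $nd$-forms on the contractible space $A\times D$. So it has a class $[\Theta]\in\mathrm{Ext}^{nd}_{\mathcal G}(\omega_f,\mathbb C)$.

2.4. *The algebraicity theorem.*

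THEOREM 2.2. *There is $\varpi\in\mathbb C^\times$ such that $\varpi^{-1}[\Theta]$ comes from $\mathrm{Ext}^{nd}_{\overline{\mathbb Q}[\mathcal G]}(\omega_f(\overline{\mathbb Q}),\overline{\mathbb Q})$. In particular it is fixed by $\Sigma$.*

*Proof.* By the Poincaré lemma, the inclusion of $\mathcal D^\bullet$ in the complex of $\mathcal D^\bullet$-valued forms on $A\times D$ is a quasi-isomorphism. Evaluation at the base point inverts it on cohomology. It follows that $\phi\mapsto\phi\otimes\Omega$ is an equivariant quasi-isomorphism from $\omega_f[-nd]$ to this complex of forms. Thus $\omega_f\cong H^{nd}(\mathcal D^\bullet)$, equivariantly for $\mathcal G$ and $\mathcal H(\mathbb A_f)$, and $[\Theta]$ is the composite

$$H^{nd}(\mathcal D^\bullet)[-nd]\simeq\mathcal D^\bullet\longrightarrow\mathbb C\tag{4}$$

in the derived category of $\mathcal G$-modules.

Each $B_\Lambda$ is isogenous to a power of an elliptic curve with complex multiplication by $k$. It therefore has a canonical model over $\overline{\mathbb Q}$, and all homomorphisms between the $B_\Lambda$ descend. The bundle $\mathcal L_\Lambda$ descends as well. Indeed, its Néron–Severi class contains a symmetric bundle defined over $\overline{\mathbb Q}$, and the two differ by a $2$-torsion point of the dual variety. A line bundle trivialized at the origin has no nontrivial automorphisms. So the whole tower of trivialized bundles descends, together with the action of $\mathcal G$.

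Let $\mathcal D_0^\bullet$ be the direct limit of the global sections of the Godement resolutions of the descended bundles. It is a complex of $\overline{\mathbb Q}[\mathcal G]$-modules with a restriction map to the origin. Flat base change, GAGA and Dolbeault's theorem give a chain of quasi-isomorphisms between $\mathcal D_0^\bullet\otimes\mathbb C$ and $\mathcal D^\bullet$. These comparisons are functorial under pullback, so they respect both $\mathcal G$ and restriction to the origin. Hence (4) is obtained by extension of scalars from the same construction for $\mathcal D_0^\bullet$.

It remains to identify the $\overline{\mathbb Q}$-form $H^{nd}(\mathcal D^\bullet_0)$ of $\omega_f$. For small $\Lambda$, a given element of $\mathcal H(\mathbb A_f)$ acts on $\mathcal L_\Lambda$ by an automorphism of finite order covering translation by a torsion point. Such an automorphism is defined over $\overline{\mathbb Q}$, so the form is stable under $\mathcal H(\mathbb A_f)$. The characteristic function of a compact open subgroup of $V(\mathbb A_{F,f})^n$ spans the space of invariants of a subgroup of $\mathcal H(\mathbb A_f)$. Some multiple of it, say by $\varpi^{-1}$, therefore lies in $H^{nd}(\mathcal D_0^\bullet)$. Its Heisenberg translates span $\varpi^{-1}\omega_f(\overline{\mathbb Q})$, which must then be all of $H^{nd}(\mathcal D_0^\bullet)$. □

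## 3. Theta forms on $\mathrm{Sp}(4)$

From now on $n=2$ and $r>0$, so that $b=2d-r$. Put $b_v=2$ for real $v$ and $b_v=3$ for complex $v$; then $b=\sum b_v$. Fix an admissible $u$, with its prime $\mathfrak q$, and let $G_{\mathfrak q}=\mathrm{Sp}(4,F_{\mathfrak q})$.

Let $\mathbf P$ be the Klingen parabolic subgroup. Its Levi factor is $\mathrm{GL}(1)\times\mathrm{SL}(2)$, the two factors acting on the first and second variables of $V^2$ respectively.

3.1. *Averages.* Let $M=\omega_f^{U_T}=M_{\mathfrak q}\otimes M^{\mathfrak q}$. For $\phi\in M$ the form $\Theta(\phi)$ descends to $(A/\mathcal E)\times D$. Write its average over translations as

$$\overline\Theta(\phi)=\sum_{I\subset\{1,\dots,r\}}dx_I\wedge\theta_I(\phi).\tag{5}$$

Each $\theta_I(\phi)$ is a closed form on $D$ of degree $2d-|I|$. The map $\theta_I$ extends to a $G_f$-equivariant map from $M$ to closed forms on the $X_U$. Let $\vartheta$ be $\theta_I$ for $I=\{1,\dots,r\}$, and let $\vartheta_i$ be $\theta_I$ for the complement of $\{i\}$. Their degrees are $b$ and $b+1$.

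The coefficients of these forms are functions

$$\theta_\Phi(g)=\int_{A/\mathcal E}\theta(\omega(a,g)\Phi)\,da,$$

where $\Phi=\Phi_\infty\otimes\phi$ and the circles act on $\Phi_\infty$ by $\kappa$. Since $V$ is anisotropic, the constant term of $\theta_\Phi$ along the Siegel parabolic is a multiple of $(\omega(g)\Phi)(0)$. This vanishes because $\kappa\neq1$. Again by anisotropy,

$$(\theta_\Phi)_{\mathbf P}(g)=\int_{A/\mathcal E}\sum_{y\in V}(\omega(a,g)\Phi)(0,y)\,da.\tag{6}$$

3.2. *The local extension.* The element $u$ acts on $M$ through its component at $\mathfrak q$, which generates $T(F_{\mathfrak q})/T(\mathcal O_{\mathfrak q})\cong\mathbb Z$. The operator $u-1$ is injective, because the points of $V_{\mathfrak q}^2$ with unbounded $u$-orbit are dense. Put

$$\Pi=M_{\mathfrak q}/(u-1)M_{\mathfrak q},\qquad\widetilde\Pi=M_{\mathfrak q}/(u-1)^2M_{\mathfrak q}.$$

Since (5) is invariant under translations, the $\theta_I$ factor through $\Pi\otimes M^{\mathfrak q}$. Multiplication by $u-1$ gives an exact sequence $0\to\Pi\to\widetilde\Pi\to\Pi\to0$ of $G_{\mathfrak q}$-modules, defined over $\overline{\mathbb Q}$. Let $\eta$ be its class.

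Let $w\in\mathrm O(V_{\mathfrak q})$ be a reflection, and denote its eigenspaces by superscripts $\pm$. The modules $\Pi^+$ and $\Pi^-$ are the full theta lifts of the trivial and sign characters of $\mathrm O(V_{\mathfrak q})$. I use two known facts. Both modules have finite length [20, Ch. 3]. Moreover $\Pi^+$ is irreducible, since for a quadratic space of even dimension at most $n$ the coinvariants of the orthogonal group form an irreducible representation of $\mathrm{Sp}(2n)$ ([24], [19]).

Because $wuw=u^{-1}$, multiplication by $u-1$ reverses the sign of $w$. So the restriction $\eta^-$ of $\eta$ to $\Pi^-$ is the class of

$$0\to\Pi^+\to\widetilde\Pi^-\to\Pi^-\to0.\tag{7}$$

LEMMA 3.1. *The sequence (7) does not split.*

*Proof.* The Gram matrix of a basis of $V_{\mathfrak q}$ defines a character of the unipotent radical of the Siegel parabolic. Apply the corresponding twisted Jacquet functor, which is exact. It takes $\mathcal S(V_{\mathfrak q}^2)$ to the Schwartz space of the set of bases with that Gram matrix, that is, to $C_c^\infty(\mathrm O(V_{\mathfrak q}))$. The stabilizer of the character in the Levi factor is a second copy of $\mathrm O(V_{\mathfrak q})$, acting by right translations.

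Thus $M_{\mathfrak q}$ goes to the group algebra $R$ of the infinite dihedral group $\langle u,w\rangle$. The module $\Pi=\Pi^+\oplus\Pi^-$ goes to $R/(u-1)$, on which right translation by $u$ is trivial. The module $\widetilde\Pi^-$ goes to the image of $(1-w)R$ in $R/(u-1)^2$. Right translation by $u$ is not trivial there, since $(1-w)(u-1)\neq0$. So $\widetilde\Pi^-\not\cong\Pi$. □

3.3. *Cuspidality.*

LEMMA 3.2. *The forms $\theta_I(\phi)$ are cuspidal for $\phi\in\Pi^-\otimes M^{\mathfrak q}$.*

*Proof.* Choose a representative with $w\phi_{\mathfrak q}=-\phi_{\mathfrak q}$. The expression (6) depends linearly on $(\omega(g_{\mathfrak q})\phi_{\mathfrak q})(0,\cdot)$, which is a $T(\mathcal O_{\mathfrak q})$-invariant function on $V_{\mathfrak q}$, odd under $w$. This linear functional is invariant under $u$: the sum over $y$ is $T(F)$-invariant, $\kappa(u)=1$, and $|u|$ is absorbed by the integral. So it suffices to show that a $T(F_{\mathfrak q})$-invariant distribution on $V_{\mathfrak q}$ that is odd under $w$ vanishes.

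Take coordinates $(s,s')$ in which the torus acts by $(ts,t^{-1}s')$ and $w$ is the interchange. On $ss'\ne0$, an invariant distribution is the product of Haar measure on the orbits with a distribution in $ss'$, and so is even. Ours is therefore supported on the axes. On the two punctured axes it is a multiple of multiplicative Haar measure, with opposite constants. The sets $\mathfrak q\mathcal O_{\mathfrak q}\times\mathcal O_{\mathfrak q}$ and $\mathcal O_{\mathfrak q}\times\mathfrak q\mathcal O_{\mathfrak q}$ are translates of each other, and testing on the difference of their characteristic functions shows that the constants are equal. Both are thus zero. What remains is a multiple of the Dirac distribution at $0$, which is even. □

3.4. *Nonvanishing at infinity.* Define a quotient of $H^b$ by

$$\mathcal N=H^b\Big/\Big(H^b_!+\sum_{\{\mathbf Q\}\ne\{\mathbf P\}}H^b_{\{\mathbf Q\}}\Big).$$

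Let $\phi_0=\phi_{0,\mathfrak q}\otimes\phi_0^{\mathfrak q}\in M$ be the characteristic function of $\widehat{\mathcal O}_L\times(1+3\widehat{\mathcal O}_L)$. The next result is close to the theorem of Rohlfs and Speh [25] on residual classes of lowest degree, but here it has a direct proof.

PROPOSITION 3.3. *The image of $[\vartheta(\phi_0)]$ in $\mathcal N$ is nonzero.*

*Proof.* (a) *A coefficient with nonzero constant term.* The variables $Y$ and the variables $Z$ each span a copy of the standard representation of $K_v$, which is $\mathrm U(2)$ or the compact symplectic group of rank two. Choose them to transform alike. The matrix $\zeta=(\zeta_{ij})$ is an injective $K_v$-equivariant function on $\mathfrak a_v\oplus\mathfrak p_v$. Decomposing the tensor square of the standard representation shows that $\zeta(\mathfrak p_v)$ spans the symmetric matrices. For complex $v$ it also shows that $\zeta(\mathfrak a_v)$ is spanned by a nondegenerate alternating matrix.

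By (3), the value of $\varphi_v$ on $\xi_1\wedge\dots\wedge\xi_{n_v}$ is the determinant of the row vectors $Y\zeta(\xi_l)$. Symmetric matrices carry a nonzero vector to every vector. So $\varphi_v$ is nonzero on $\Lambda^{\rm top}\mathfrak a_v\otimes\Lambda^{b_v}\mathfrak p_v$. Its values there span all homogeneous polynomials of degree $n_v$ in $Y$, since these form an irreducible $K_v$-module.

Let $\ell_v:L_v\to\mathbb C$ be a ring homomorphism over $\mathbb R$ that is conjugate-linear on $k$. Multiplication by $\ell_v(y_2)$ on $\mathcal S(V_v^2)$ is a Heisenberg operator of weight $1$, so it is a combination of the $Y_i$ and the $\partial/\partial Z_j$. Applying it $n_v$ times to the vacuum gives a homogeneous polynomial in $Y$. Hence $\theta_\Phi$ is a coefficient of $\vartheta(\phi_0)$ for

$$\Phi=\Phi_\infty\otimes\phi_0,\qquad\Phi_\infty(y_1,y_2)=\prod_v\ell_v(y_2)^{n_v}\cdot(\text{the Gaussian}).$$

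Let $h$ be the restriction of $(\theta_\Phi)_{\mathbf P}$ to $\mathrm{SL}(2,\mathbb A_F)$. Consider its Fourier coefficient of index $1$ at the identity. In (6) only the $y$ of norm $1$ in $1+3\mathcal O_L$ contribute to it, and these are the elements of $\mathcal E$. As $\kappa$ is trivial on $\mathcal E$, the coefficient unfolds to $\int_A\Phi_\infty(0,a)\,da$, which is positive. So $h\ne0$.

(b) *A submodule containing all cochains of degree $b-1$.* Let $\mathcal T$ be the space of functions

$$m\mapsto\int_{A/\mathcal E}\sum_{y\in V}(\omega(a,m)\Psi)(y)\,da$$

on $[\mathrm{SL}(2)]=\mathrm{SL}(2,F)\backslash\mathrm{SL}(2,\mathbb A_F)$. Here $\Psi\in\mathcal S(V(\mathbb A_F))$ is $U_T$-invariant and transforms under the circles by the same character $\kappa$. This space contains $h$ and is stable under right translation. Its elements are cuspidal, because $\kappa\ne1$, and so decay rapidly.

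Let $K'_v=K_v\cap\mathrm{SL}(2,F_v)$. In the Fock model of $\mathcal S(V_v)$, the part of weight $n_v$ is $\bigoplus_{j\ge0}\mathrm{Sym}^{j+n_v}(Y)\otimes\mathrm{Sym}^j(Z)$. For real $v$ the weights of $K'_v$ on it have absolute values $2j+3$, the vacuum contributing $1$. For complex $v$ all its $\mathrm{SU}(2)$-types have highest weight at least $4$. In both cases every $K'_v$-type of $\mathcal T$ has a weight of absolute value greater than $b_v$.

Let $S'\subset S_\infty$ consist of those $f$ for which $m\mapsto f_{\mathbf P}(mg)$ is orthogonal to $\mathcal T$ for all $g\in\mathbf G(\mathbb A)$. It is a $(\mathfrak g,K)$-submodule, and it contains $S_{\{\mathbf Q\}}$ for $\{\mathbf Q\}\neq\{\mathbf P\}$.

I claim that every cochain in $\mathrm{Hom}_K(\Lambda^{b-1}\mathfrak p,S_\infty)$ takes values in $S'$. In each summand $\bigotimes\Lambda^{j_v}\mathfrak p_v$ of $\Lambda^{b-1}\mathfrak p$, some $j_v$ is less than $b_v$. The nonzero weights of $\mathfrak p_v\otimes\mathbb C$ have multiplicity one and lie among $(\pm2,0)$, $(0,\pm2)$, $(\pm1,\pm1)$. So at that place the $K'_v$-weights on $\Lambda^{j_v}\mathfrak p_v$ have absolute value at most $b_v$. By the Iwasawa decomposition, and since the summand is $K$-stable, it suffices to test orthogonality for $g\in\mathrm{GL}(1,F\otimes\mathbb R)\times G_f$. Such $g$ commute with $K'_v$, and the claim follows from orthogonality of distinct $K'_v$-types.

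(c) *Conclusion.* Suppose the proposition is false. Then

$$\vartheta(\phi_0)=\mu+\mu'+d\nu,$$

where $\mu$ has compact support, $\mu'$ has coefficients in $S'$, and $\nu$ has coefficients in $S_\infty$. By (b), $d\nu$ has coefficients in $S'$. So $\theta_\Phi$ is congruent modulo $S'$ to a compactly supported function.

For $t>0$, embedded diagonally in $\mathrm{GL}(1,F\otimes\mathbb R)$, put

$$\lambda_t(f)=\int_{[\mathrm{SL}(2)]}f_{\mathbf P}(mt)\,\overline{h(m)}\,dm.$$

This functional vanishes on $S'$. By Mahler's criterion it vanishes on a given compactly supported function once $t$ is large. But (6) gives $\lambda_t(\theta_\Phi)=t^d\|h\|^2\ne0$, a contradiction. □

3.5. *Semisimplicity.*

PROPOSITION 3.4. *The $G_{\mathfrak q}$-module $\mathcal N$ is semisimple.*

*Proof.* It is enough to treat $H^b_{\{\mathbf P\}}$, of which $\mathcal N$ is a quotient. Let $\mathcal A\subset S_{\{\mathbf P\}}$ be the space of automorphic forms with the generalized infinitesimal character of the trivial representation. Let $\mathcal A^2\subset\mathcal A$ be the subspace of square-integrable forms.

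I use two theorems of Franke [10]; the case of a maximal parabolic subgroup is made explicit in [12]. First, $H^*_{\{\mathbf P\}}=H^*(\mathfrak g,K;\mathcal A)$. Second, $\mathcal A/\mathcal A^2$ is a sum of direct summands of unitarily normalized induced modules

$$\mathrm{Ind}_{\mathbf P}^{\mathbf G}\big(\chi|\cdot|^s\otimes\tau\otimes\mathrm{Sym}(\mathfrak a_{\mathbf P})\big),\qquad s\ge0.$$

Here $\chi$ is a unitary Hecke character trivial on the diagonal $\mathbb R_{>0}$, $\tau$ is a cuspidal representation of $\mathrm{SL}(2)$, and the last factor consists of derivatives in $s$.

Compute the cohomology of such a module by Shapiro's lemma and Kostant's theorem ([7, III.3.3]). A contribution is indexed by a Kostant representative at each of the $d$ embeddings of $F$. The representatives of lengths $l=0,1,2,3$ carry $\rho=(2,1)$ to vectors with first coordinate $-e(l)$, where $e(l)=-2,-1,1,2$. A nonzero contribution requires $\sum e(l)=ds\ge0$. Since $2e(l)\le3l-4$, the total length is at least $4d/3$.

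The archimedean components of $\tau$ are infinite-dimensional, so each adds at least $1$ to the degree. Thus $\mathcal A/\mathcal A^2$ has no cohomology below degree

$$\tfrac43d+r_1+r_2=\tfrac13(7r_1+11r_2)>b.$$

Hence $H^b_{\{\mathbf P\}}$ is a quotient of $H^b(\mathfrak g,K;\mathcal A^2)$. The latter is semisimple, because $\mathcal A^2$ is a direct sum of irreducible modules. □

## 4. Galois conjugation

4.1. *Conjugating the theta forms.* In this section morphisms are taken in the derived category of smooth $G_{\mathfrak q}$-modules. Evaluate $\varpi^{-1}\vartheta$ and $\varpi^{-1}\vartheta_i$ on $\Pi\otimes\phi_0^{\mathfrak q}$. By 1.3 this gives

$$f\in\mathrm{Ext}^b(\Pi,C^\bullet),\qquad f_i\in\mathrm{Ext}^{b+1}(\Pi,C^\bullet).$$

PROPOSITION 4.1. *For $\sigma\in\Sigma$ we have $\sigma f=f$ and*

$$\sigma f_i-f_i=\pm(c_i-\sigma c_i)\,f\circ\eta.$$

*Proof.* Restrict $[\Theta]$ to the module $M$ and to the subgroup $\mathcal E\times u^{\mathbb Z}\times\mathbf G(\mathbb Q)$ of $\mathcal G$. The Green's operator of the flat torus $A/\mathcal E$ gives a homotopy from the identity to averaging. This homotopy commutes with translations and with $\mathbf G(\mathbb Q)$, so $[\Theta]=[\overline\Theta]$.

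The invariant form $dx_i$ represents the homomorphism $t\mapsto x_i(|t|)$ in $H^1(\mathcal E\times u^{\mathbb Z},\mathbb C)$. In the basis dual to $\varepsilon_1,\dots,\varepsilon_r,u$, this is $\varepsilon_i^*+c_iu^*$. By (5),

$$[\Theta]=\sum_I\pm\prod_{i\in I}(\varepsilon_i^*+c_iu^*)\cup[\theta_I].$$

Since $\mathcal E$ acts trivially on $M$, there is a $\Sigma$-equivariant Künneth decomposition

$$\mathrm{Ext}^*_{\mathcal E\times u^{\mathbb Z}\times\mathbf G(\mathbb Q)}(M,\mathbb C)=\Lambda^*_{\mathbb Q}(\varepsilon_1^*,\dots,\varepsilon_r^*)\otimes\mathrm{Ext}^*_{u^{\mathbb Z}\times\mathbf G(\mathbb Q)}(M,\mathbb C).$$

Take the coefficients of $\prod_j\varepsilon_j^*$ and of $\prod_{j\ne i}\varepsilon_j^*$. By Theorem 2.2, the classes

$$\varpi^{-1}[\vartheta]\qquad\text{and}\qquad\varpi^{-1}\big([\vartheta_i]\pm c_i\,u^*\cup[\vartheta]\big)$$

are fixed by $\Sigma$.

Because $u-1$ is injective on $M$, inflation is an isomorphism

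$$\mathrm{Ext}^*_{\mathbf G(\mathbb Q)}(M/(u-1)M,\mathbb C)\cong\mathrm{Ext}^*_{u^{\mathbb Z}\times\mathbf G(\mathbb Q)}(M,\mathbb C).$$

On the right, cup product with $u^*$ is composition with the self-extension $M\otimes\mathbb C[u]/(u-1)^2$ of $M$. The $u$-coinvariants of this extension are $M/(u-1)^2M$. So on the left, cup product with $u^*$ becomes composition with $\pm\eta\otimes M^{\mathfrak q}$.

Now apply Lemma 1.1, and restrict to the group $G_{\mathfrak q}$ and the submodule $\Pi\otimes\phi_0^{\mathfrak q}$. We find that $f$ and $f_i\pm c_i\,f\circ\eta$ are fixed by $\Sigma$. Since $\eta$ is also fixed, the formula follows. □

4.2. *Compact supports.* By Lemma 3.2, the restriction of $f_i$ to $\Pi^-$ is given by cuspidal forms. These define a lift

$$g_i\in\mathrm{Ext}^{b+1}(\Pi^-,C_c^\bullet),$$

and $H(g_i)$ takes values in $H^{b+1}_{c,\rm cusp}$.

PROPOSITION 4.2. *Let $\sigma\in\Sigma$ and $e=\sigma g_i-g_i$. The image of $H(e)$ lies in the kernel of $H^{b+1}_c\to H^{b+1}$. If $\sigma c_i\ne c_i$, then $H(e)\neq0$.*

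*Proof.* By Proposition 4.1, the image of $e$ in $\mathrm{Ext}^{b+1}(\Pi^-,C^\bullet)$ is $\pm(c_i-\sigma c_i)f\circ\eta^-$. This induces zero on cohomology, which proves the first assertion.

Suppose that $H(e)=0$ and $\sigma c_i\ne c_i$. By 1.4, the class $\langle e\rangle\in\mathrm{Ext}^1(\Pi^-,H^b_c)$ maps to a nonzero multiple of $H(f)_*\eta^-$ in $\mathrm{Ext}^1(\Pi^-,H^b)$. Let $\bar f:\Pi\to\mathcal N$ be the map induced by $H(f)$. Since $H_c^b\to\mathcal N$ is zero,

$$\bar f_*\eta^-=0\quad\text{in }\mathrm{Ext}^1(\Pi^-,\mathcal N).$$

The map $\bar f$ kills $\Pi^-$ by Lemma 3.2, and it is nonzero by Proposition 3.3. So it is injective on the irreducible module $\Pi^+$. By Proposition 3.4 it identifies $\Pi^+$ with a direct summand of $\mathcal N$. Hence $\mathrm{Ext}^1(\Pi^-,\Pi^+)\to\mathrm{Ext}^1(\Pi^-,\mathcal N)$ is injective, and $\eta^-=0$. This contradicts Lemma 3.1. □

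4.3. *The main theorem.* The following statement, together with Lemma 1.2 and the duality in 1.2, implies Theorem A.

THEOREM 4.3. *Let $u$ be admissible. There is a compact open subgroup $U_0\subset G_f$ with the following property. If $U\subset U_0$ is neat and $\sigma\in\Sigma$ preserves $H^{b+1}_{c,\rm cusp}(X_U)$, then $\sigma$ fixes $c_1(u),\dots,c_r(u)$.*

*Proof.* The module $\Pi^-$ has finite length, so it is generated by finitely many $\overline{\mathbb Q}$-rational vectors $\xi$. Let $U_0$ fix all the $\xi\otimes\phi_0^{\mathfrak q}$.

Suppose that $\sigma c_i\ne c_i$. By Proposition 4.2, $H(e)(\xi)\ne0$ for one of these generators. Put $\gamma=H(g_i)(\xi)\in H^{b+1}_{c,\rm cusp}(X_U)$. Then $\sigma\gamma-\gamma=H(e)(\xi)$ is a nonzero element of the kernel of $H_c^{b+1}\to H^{b+1}$. By 1.2 it does not lie in $H^{b+1}_{c,\rm cusp}$, and so neither does $\sigma\gamma$. □

*Proof of Corollary A.* Choose $u$ as in Lemma 1.2, and choose $\sigma$ moving some $c_i$. Take the cuspidal form $\varpi^{-1}\vartheta_i(\xi\otimes\phi_0^{\mathfrak q})$ from the last proof. By Proposition 4.1 its class in $H^{b+1}(X_U,\mathbb C)$ is fixed by all of $\Sigma$, so its periods over compact cycles are algebraic. Its class $\gamma$ in $H_c^{b+1}(X_U,\mathbb C)$ is not fixed by $\sigma$. So it has a transcendental period over some cycle of the Borel–Serre compactification relative to the boundary. □

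## 5. Larger groups

This section proves Theorem B. By Theorem A we may assume that the rank is at least three. Let $\mathbf Q=\mathbf M\mathbf N$ be a standard parabolic subgroup of $\mathbf G'$ whose Levi factor has derived group $\mathbf G=\mathrm{Res}_{F/\mathbb Q}\mathrm{Sp}(4)$.

5.1. *A rational restriction map.* Let $\lambda=2\rho_{\mathbf Q}$. For an integer $s>0$, let $E_s$ be the irreducible representation of $\mathbf G'$ with lowest weight $-s\lambda$. It is defined over $\mathbb Q$. Its projection $\ell:E_s\to\mathbb C$ to the $\mathbf N$-coinvariants is rational and invariant under $\mathbf G\mathbf N$.

Let $\Gamma'\subset\mathbf G'(\mathbb Q)$ be a neat congruence subgroup. Restrict a class to $\Gamma'\cap\mathbf G\mathbf N$, apply $\ell$, and integrate over the compact nilmanifold of $\Gamma'\cap\mathbf N$. This gives a $\Sigma$-equivariant map

$$\mathrm{res}:H^{j+\dim\mathbf N}(\Gamma',E_s)\longrightarrow H^j.$$

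On coefficients it takes the constant term along $\mathbf Q$ and restricts it to $\mathbf G$.

Each standard parabolic subgroup $\mathbf R$ of $\mathbf G$ corresponds to a standard parabolic subgroup $\mathbf R'\subset\mathbf Q$ of $\mathbf G'$. The four groups $\mathbf R'$ are pairwise nonassociate, since the root systems of their Levi factors over $F$ are empty, a short $A_1$, a long $A_1$, and $B_2$. By transitivity of constant terms and the definition in 1.2, $\mathrm{res}$ carries the summand $\{\mathbf R'\}$ into the summand $\{\mathbf R\}$. It kills all remaining summands.

5.2. *Eisenstein lifts.*

LEMMA 5.1. *Every class in $H^j$ lies in the image of $\mathrm{res}$ for some $\Gamma'$ and some $s$.*

*Proof.* By [10], the class is represented by a closed form $\alpha$ with automorphic coefficients, invariant under a congruence subgroup $\Gamma$. Let $\mathbf Z$ be the connected centre of $\mathbf M$. Arithmetic subgroups of the torus $\mathbf M/\mathbf G$ are congruence subgroups, by Chevalley's theorem. So for small $\Gamma'$ the image of $\Gamma'_{\mathbf Q}=\Gamma'\cap\mathbf Q$ in $\mathbf M$ lies in $\Gamma\cdot\mathbf Z(\mathbb Q)$.

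Let $v_0\in E_s$ be the lowest weight vector with $\ell(v_0)=1$. In horospherical coordinates, consider

$$\tilde\alpha=(\alpha\wedge dn)\otimes nv_0,$$

where $n\in\mathbf N(\mathbb R)$ and the invariant volume form $dn$ gives the nilmanifold volume one. This is a closed $\Gamma'_{\mathbf Q}$-equivariant form. Its coefficients transform under the split component $A_{\mathbf Q}$ by $(s+1)\lambda$. For large $s$ the Eisenstein series $\sum_{\Gamma'_{\mathbf Q}\backslash\Gamma'}\gamma^*\tilde\alpha$ converges absolutely, with all derivatives, and defines a closed form.

Apply the constant term formula for Eisenstein series induced from an arbitrary automorphic form [3]. The constant term along $\mathbf Q$ is $\tilde\alpha$ plus terms indexed by Weyl elements $w$ outside the Weyl group of $\mathbf M$. The $A_{\mathbf Q}$-exponents of those terms are $s\,(w\lambda)|_{A_{\mathbf Q}}+O(1)$ as $s\to\infty$. Since $w\lambda\ne\lambda$ and the two have the same length, $(w\lambda)|_{A_{\mathbf Q}}\neq\lambda$. For large $s$, all these exponents therefore differ from $(s+1)\lambda$.

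Compute $\mathrm{res}$ on the slice through $a\in A_{\mathbf Q}$. The resulting class does not depend on $a$. The term $\tilde\alpha$ contributes $\pm[\alpha]$. The others contribute a sum of nontrivial characters of $a$ times polynomials in $\log a$, and this sum must vanish. □

*Proof of Theorem B.* By Theorem A there are $\mathbf R$, $\sigma\in\Sigma$ and $\alpha\in H^j_{\{\mathbf R\}}$ with $\sigma\alpha\notin H^j_{\{\mathbf R\}}$. By Lemma 5.1 and 5.1, $\alpha=\mathrm{res}(\alpha')$ with $\alpha'$ in the summand $\{\mathbf R'\}$. Since $\mathrm{res}(\sigma\alpha')=\sigma\alpha$, the class $\sigma\alpha'$ does not lie in that summand. □

## 6. Complements

6.1. *Weighted cohomology.* The failure extends to a range of the groups $W^{\overline p}H^*$ of [22], with the rational structure of [11].

PROPOSITION 6.1. *In the situation of Theorem A, let $p$ be a weight whose restriction to the split centre of the Levi factor of $\mathbf P$ satisfies $p_{\mathbf P}\ge-\rho_{\mathbf P}/2$. Then the cuspidal summand of $W^{\overline p}H^{b+1}$ is not defined over $\overline{\mathbb Q}$.*

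*Proof.* By [22, Cor. A and 5.8], $W^{\overline p}H^*$ is the $(\mathfrak g,K)$-cohomology of a module $S$ with $S_{-\infty}\subset S\subset S_\infty$. On Siegel sets the functions in $S$ are bounded by $a^{-p}$ times any negative power of the logarithm of the height.

Let $f\in S$, and let $m$ lie in a Siegel set of $\mathrm{SL}(2)$, with height $y$. For $y\le t$ the hypothesis gives $f_{\mathbf P}(mt)=O(t^dy^N/\log t)$ for some $N$. For $y>t$, moderate growth bounds $f_{\mathbf P}(mt)$ by a power of $y$. Since $h$ decays rapidly, $\lambda_t(f)=o(t^d)$. So Proposition 3.3 remains true when $H_!^b$ is replaced by the image of $W^{\overline p}H^b$ in the definition of $\mathcal N$.

Now compose $e$ with the map to the complex of $S$. The proof of Proposition 4.2 shows that this composite is nonzero on cohomology when $\sigma c_i\ne c_i$. The map $H_c^*\to W^{\overline p}H^*$ is rational, and the cuspidal summand of $W^{\overline p}H^*$ injects into $H^*$. The proof of Theorem 4.3 therefore applies. □

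6.2. *Units and rational structures.* The forms $\theta_I$ can be defined by (5) for any $n$. Restricting Theorem 2.2 to $\mathcal E\times\mathbf G(\mathbb Q)$ shows that $\varpi^{-1}[\theta_I(\phi)]$ is an algebraic class in ordinary cohomology, for every $I$ and every algebraic $\phi\in M$. So a single period serves in all the degrees $nd-r,\dots,nd$, once $\mathfrak a$ is given the rational structure of the unit lattice. For $n=1$ these are dihedral cusp forms, and this is the kind of behaviour predicted by Prasanna and Venkatesh [23]. Theorem A arises because an admissible $u$ is not rational for this structure.

6.3. *Open cases.* The argument needs a complex place, and it says nothing about Shimura varieties. It also leaves open whether the cuspidal summand of *ordinary* cohomology is always rational. What fails here is the rationality of its Eisenstein complement, or equivalently of its canonical lift to cohomology with compact supports.
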